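\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Local cohomology of semistable algebras]{Local cohomology modules of semistable algebras have finitely many associated primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $V$ be a discrete valuation ring of mixed characteristic with uniformizer $\pi$, and let $A$ be a finitely generated $V$-algebra with semistable, or more generally toroidal, reduction. We prove that every local cohomology module $H^i_I(A)$ has finitely many associated primes. We prove the same for $V[[x,y,z_1,\dots,z_m]]/(xy-\pi)$. This extends the known cases of Lyubeznik's finiteness conjecture from good reduction to semistable reduction.
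\end{abstract}

\maketitle

\section{Introduction.}
We fix a discrete valuation ring $V$ of mixed characteristic, with uniformizer $\pi$ and residue characteristic $p$. A finitely generated $V$-algebra $A$ is \emph{semistable} if ${\rm Spec}\,A$ has an \'etale cover by affine schemes, each smooth over a ring $V[x_1,\dots,x_r]/(x_1\cdots x_r-\pi)$. We call $A$ \emph{toroidal} if the same holds with the more general rings $V[\Gamma]/(x^\gamma-\pi)$, where $\Gamma$ is a normal affine monoid and $0\ne\gamma\in\Gamma$. Rings of this kind are the local models of log smooth schemes \cite[3.5]{Kato}. We prove the following.

\begin{theorem}\label{main}
If $A$ is a toroidal $V$-algebra, in particular if it is semistable, then $H^i_I(A)$ has finitely many associated primes for every ideal $I$ and every $i$.
\end{theorem}

\begin{theorem}\label{complete}
The same holds for $A=V[[x,y,z_1,\dots,z_m]]/(x^\lambda y^\mu-\pi)$, where $V$ is complete, $\lambda\geq 1$ and $\mu\geq 0$.
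\end{theorem}

Lyubeznik \cite{Ly1} conjectured that this finiteness holds for all regular rings. It was proved by Huneke and Sharp \cite{HuSh} in characteristic $p>0$. Lyubeznik proved it for local rings and affine algebras in characteristic $0$ \cite{Ly1} and for unramified local rings \cite{Ly3}. Bhatt, Blickle, Lyubeznik, Singh and Zhang \cite{BBLSZ} proved it for smooth algebras over $\mathbb Z$ or $V$. L. Ma \cite{Ma} has recently shown that it fails for some ramified regular local rings, so a restriction on the special fiber is unavoidable.

Little was known when the special fiber is singular. For regular local rings, finiteness holds in dimension at most four \cite{Mar}, and it holds for the primes not containing $p$ \cite{NB2}. N\'u\~nez-Betancourt \cite{NB3}, working on a question of Hochster, singled out $V[[x,y,z_1,\dots,z_m]]/(xy-\pi)$ as the simplest unknown case and obtained partial results under restrictions on $I$. Theorem \ref{complete} settles that case. As far as we know, Theorem \ref{main} is new already for its polynomial analogue. Together with \cite{BBLSZ} it gives a global statement.

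\begin{corollary}\label{global}
Let $A$ be a finitely generated algebra over the ring of integers of a number field, semistable at every prime. Then every $H^i_I(A)$ has finitely many associated primes.
\end{corollary}

The proofs in \cite{Ly3,BBLSZ} lift the differential operators of the special fiber and use the finite length of its local cohomology modules. We start in the same way, but we can lift only the logarithmic operators, and over these even $k[x]$ has infinite length. What we show is that all the logarithmic quotients of $k[x_1,\dots,x_n]_f$, taken together, have finitely many associated primes.

Our main tool is the approach to holonomicity in Lyubeznik's paper \cite{Ly}, which builds on Bavula's \cite{Ba}. There a module is holonomic if it has a filtration of minimal growth, and no generators or Frobenius structure are required. This lets us treat uniformly an uncountable family of modules indexed by $p$-adic weights. The growth estimate bounds the number of primes occurring in each weight and the degrees of all of them. A compactness argument then finishes the proof.

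We also borrow several other ideas. The use of $p$-adic weights follows Bitoun \cite{Bi}, the reduction of degrees by Frobenius roots follows \cite{ABL}, and the use of ultrapowers follows \cite{vdDS}. The idea of bounding the types of composition factors, rather than their number, appears in \cite{NB3}. For Theorem \ref{complete}, where degrees are not available, we adapt the discreteness arguments of \cite{BMS,KLZ} to a filtration close to the one in \cite{St}.

\section{Preliminaries.}
We say that a Noetherian ring $A$ has property (FA) if every $H^i_I(A)$ has finitely many associated primes.

\begin{proposition}\label{descent}
(a) (cf. \cite{NB1}) Let $A\to A'$ be a map of Noetherian rings which is faithfully flat, or split as a map of $A$-modules. If $A'$ has (FA), so does $A$.

(b) If all polynomial rings over a Noetherian ring $\Lambda$ have (FA), so does every smooth $\Lambda$-algebra $A$.
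\end{proposition}

\emph{Proof.} (a) The map $H^i_I(A)\to H^i_{IA'}(A')$ is injective, and the associated primes in $A$ of an $A'$-module are the contractions of its associated primes in $A'$.

(b) Write $A=B/\mathfrak a$ with $B$ a polynomial ring over $\Lambda$, and let $J\subset B$ be the preimage of $I$. Cover ${\rm Spec}\,A$ by finitely many ${\rm Spec}\,A_g$, with $g\in B$, such that $\mathfrak aB_g$ is generated by a regular sequence $t_1,\dots,t_c$. By smoothness the $\mathfrak a$-adic completion of $B_g$ is isomorphic to $A_g[[t_1,\dots,t_c]]$. The only non-zero local cohomology module of this ring with support in $(t)$ is the $c$-th, and it is free over $A_g$. Hence
$$H^{i+c}_J(B_g)\cong H^i_I(A_g)\otimes_{A_g}H^c_{(t)}(A_g[[t]]).$$
The submodule killed by $\mathfrak a$ is $H^i_I(A_g)$, so its associated primes are among those of $H^{i+c}_J(B)$. \qed

\medskip

From now on $k$ is an algebraically closed field of characteristic $p$, and $q$ always denotes a power $p^e$. Let $R=k[x_1,\dots,x_n]$. The operator $D_{t,i}$ takes the coefficient of $s^t$ after the substitution $x_i\mapsto x_i+s$. Together with $R$ these operators generate the ring $\mathcal D$ of differential operators. We write $\mathcal F_j\subset\mathcal D$ for the span of the products $x^bD_{t_1,1}\cdots D_{t_n,n}$ with $|b|+|t|\leq j$.

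A \emph{$k$-filtration} of a $\mathcal D$-module $M$ is an exhaustive ascending chain of subspaces $M_0\subset M_1\subset\cdots$ with $\mathcal F_jM_i\subset M_{i+j}$. The module is \emph{holonomic} if it has a $k$-filtration with $\dim_kM_i=O(i^n)$. We quote \cite[3.5, 3.6 and its proof]{Ly}.

\begin{proposition}\label{Lyub}
(a) A holonomic $\mathcal D$-module has finite length.

(b) If $0\ne f\in R$ has degree $d$, then the spaces
$$M_i=\{h/f^i\mid \deg h\leq (d+1)i\}$$
form a $k$-filtration of $M=R_f$, and $\dim_kM_i\leq (d+1)^n(i+1)^n$.
\end{proposition}

The elements of a $\mathcal D$-module that are killed by a power of a given ideal form a submodule. Therefore a simple $\mathcal D$-module has exactly one associated prime. It follows that the quotients of a $\mathcal D$-module of finite length have finitely many associated primes in total. The same is true over power series rings.

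We need a version of Bernstein's inequality that detects the degree of the support. For a prime $Q\subset R$ let $H_Q(i)$ be the dimension of the image in $R/Q$ of the polynomials of degree at most $i$.

\begin{proposition}\label{Bern}
(cf. \cite[3.1]{Ly}) Let $u$ be an element of a $\mathcal D$-module whose annihilator in $R$ is a prime $Q$ of height $h$. Then $\dim_k\mathcal F_{2i}u\geq \binom{i+h}{h}H_Q(i)$.
\end{proposition}

\emph{Proof.} By the Jacobian criterion we can renumber the variables and choose $g_1,\dots,g_h\in Q$ so that $\Delta=(\partial g_l/\partial x_j)_{l,j\leq h}$ has determinant outside $Q$. For $t\in\mathbb N^h$ put $D_t=D_{t_1,1}\cdots D_{t_h,h}$. We claim that a relation $\sum_tD_tv_t=0$ with $v_t\in Ru$ forces all $v_t$ to vanish. The proposition follows by taking $|t|\leq i$ and letting $v_t$ range over the multiples of $u$ by polynomials of degree at most $i$.

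Suppose some $v_t\ne0$, and let $T$ be the largest $|t|$ for which this happens. Let $s\in\mathbb N^h$ with $|s|=T$. Since each $g_l$ kills $v_t$, we have
$$g^sD_tv_t=\big(({\rm ad}\,g)^sD_t\big)v_t.$$
The operator on the right is zero if $|t|<T$. If $|t|=T$ it is multiplication by $(-1)^Tc_{s,t}$, where $c_{s,t}$ is the coefficient of $\xi^t$ in $\prod_l(\sum_j\Delta_{lj}\xi_j)^{s_l}$. Thus $\sum_{|t|=T}c_{s,t}v_t=0$ for all such $s$. The matrix $(c_{s,t})$ is the $T$-th symmetric power of $\Delta$, so its determinant lies outside $Q$. As $Ru\cong R/Q$, we get $v_t=0$ for $|t|=T$, a contradiction. \qed

\begin{definition}
Put $E_{t,i}=x_i^tD_{t,i}$. An $R$-submodule of a $\mathcal D$-module is logarithmic if it is stable under all the $E_{t,i}$.
\end{definition}

Fix a non-zero multiple $f$ of $x_1\cdots x_n$, of degree $d$, and filter $M=R_f$ as in \ref{Lyub}. Writing $M^q$ for the subring of $q$-th powers, we have
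\begin{equation}\label{dec}
M=\bigoplus_{0\leq b_1,\dots,b_n<q}x^bM^q.
\end{equation}
For $t<q$ the operator $E_{t,i}$ is $M^q$-linear, so it acts on $x^bM^q$ by the scalar $\binom{b_i}{t}$. The matrix of the $\binom bt$ with $0\leq b,t<q$ is unitriangular. Hence the projections onto the summands of (\ref{dec}) have the same $\mathbb F_p$-span as the products $E_{t_1,1}\cdots E_{t_n,n}$ with all $t_i<q$. In particular, an $R$-submodule of $M$ is logarithmic if and only if it is stable under these projections for every $q$.

\begin{proposition}\label{small}
Let $N\subset M$ be logarithmic and let $P$ be an associated prime of $M/N$. Then $P=(N':u)$ for some logarithmic $N'\subset M$ and some $u\in M_1$.
\end{proposition}

\emph{Proof.} Let $P=(N:v)$ and choose $q$ with $v\in M_q$. Then $v=h/f^q$ with $\deg h\leq(d+1)q$, and $h=\sum_bx^bh_b^q$ with $\deg h_b\leq d+1$. So $v=\sum_bx^bu_b^q$ with $u_b=h_b/f\in M_1$.

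Put $N_b=\{w\in M\mid x^bw^q\in N\}$. This is an $R$-submodule. If $w=\sum_cx^cw_c^{q'}$ is the decomposition (\ref{dec}) of $w$ for $q'$, then $x^bw^q=\sum_cx^{b+qc}w_c^{qq'}$ is that of $x^bw^q$ for $qq'$. Hence $N_b$ is logarithmic.

An element $g\in R$ lies in $P$ if and only if $g^qv\in N$, and this holds if and only if $gu_b\in N_b$ for all $b$. Thus $P=\bigcap_b(N_b:u_b)$. Being prime, $P$ equals one of these ideals. \qed

\section{Proof of Theorem \ref{main}}

We keep $M=R_f$ as above. Write $n=r+m$, let $S=k[x_{r+1},\dots,x_n]$, and let $\mathcal D_S\subset\mathcal D$ be its ring of differential operators.

For $\alpha\in\mathbb Z_p^r$ let $\epsilon_{q,\alpha}$ be the projection onto the sum of those summands of (\ref{dec}) with $b_i\equiv\alpha_i \pmod q$ for all $i\leq r$. It is an $\mathbb F_p$-linear combination of the products $E_{t_1,1}\cdots E_{t_r,r}$ with $t_i<q$. So it lies in $\mathcal F_{2rq}$ and commutes with $\mathcal D_S$. We have
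$$\epsilon_{pq,\alpha}\epsilon_{q,\alpha}=\epsilon_{pq,\alpha},\qquad x^c\epsilon_{q,\alpha}=\epsilon_{q,\alpha+c}\,x^c\quad(c\in\mathbb N^r).$$
The kernels of the $\epsilon_{q,\alpha}$ therefore increase with $q$, and
$$M(\alpha)=M\Big/\bigcup_q\ker\epsilon_{q,\alpha}$$
is a $\mathcal D_S$-module. Everything rests on the following estimate, which is uniform in $\alpha$.

\begin{proposition}\label{growth}
Let $M(\alpha)_i$ be the image of $M_i$ in $M(\alpha)$. Then
$$\dim_kM(\alpha)_i\leq C(i+1)^m,\qquad\text{where } C=\big(p(d+1)(3n+1)\big)^n.$$
In particular, $M(\alpha)$ is a holonomic $\mathcal D_S$-module.
\end{proposition}

\emph{Proof.} Choose $q$ with $i<q\leq p(i+1)$. Let $v_1,\dots,v_\ell\in M_i$ be linearly independent in $M(\alpha)$. Then the $\epsilon_{q,\alpha}v_j$ are linearly independent in $M$. Consider the $\ell q^r$ elements
$$x^c\epsilon_{q,\alpha}v_j,\qquad 1\leq j\leq\ell,\quad 0\leq c_1,\dots,c_r<q.$$
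Multiplication by $x^c$ is injective and maps $\epsilon_{q,\alpha}M$ into $\epsilon_{q,\alpha+c}M$. The sum of the latter spaces is direct, so our elements are linearly independent. They lie in $M_{i+3rq}$, and \ref{Lyub}(b) gives $\ell q^r\leq((d+1)(3r+1)q)^n$. This implies the inequality. The spaces $M(\alpha)_i$ form a $k$-filtration because the $M_i$ do. \qed

\begin{definition}
A witness for a prime $Q\subset S$ is a pair $(u,\alpha)\in M_1\times\mathbb Z_p^r$ such that $Q$ is the annihilator of the image of $u$ in some quotient of the $\mathcal D_S$-module $M(\alpha)$. We call $\alpha$ its weight.
\end{definition}

\begin{corollary}\label{bounds}
(a) Only finitely many primes have a witness of a given weight.

(b) There is a constant $C'$ such that $H_Q(i)\leq C'(i+1)^{\dim S/Q}$ for all $i$ and all primes $Q$ that have a witness.
\end{corollary}

\emph{Proof.} By \ref{growth} and \ref{Lyub}(a) each $M(\alpha)$ has finite length, which gives (a). If $Q$ has height $h$ and has a witness $(u,\alpha)$, then \ref{Bern} and \ref{growth} give
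$$\frac{(i+1)^h}{h!}H_Q(i)\leq\dim_kM(\alpha)_{2i+1}\leq 2^mC(i+1)^m.$$
So (b) holds with $C'=2^mm!\,C$. \qed

\begin{proposition}\label{allweights}
Only finitely many primes of $S$ have a witness.
\end{proposition}

\emph{Proof.} Suppose $Q_1,Q_2,\dots$ are distinct primes with witnesses $(u_j,\alpha_j)$. Fix a non-principal ultrafilter on the set of indices $j$; the words ``almost all'' refer to it. Let $K$ be the corresponding ultrapower of $k$. It is an algebraically closed field containing $k$.

If $X$ is a $k$-vector space, the elements $v$ of $X_K=K\otimes_kX$ are the sequences $(v_j)$ contained in a finite-dimensional subspace of $X$, up to equality for almost all $j$. This description is compatible with $k$-bilinear maps. Note that $M_K=K[x_1,\dots,x_n]_f$, so all our results apply to it.

Since $M_1$ is finite-dimensional, the $u_j$ define an element $u\in(M_1)_K$. Since $\mathbb Z_p^r$ is compact, the $\alpha_j$ have a limit $\alpha$ along the ultrafilter. The set
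$$Q=\{h\in S_K\mid h_j\in Q_j\text{ for almost all }j\}$$
is a prime ideal of $S_K$.

We claim that $(u,\alpha)$ is a witness for $Q$. It suffices to show that the annihilator of $u$ in $M_K(\alpha)/(\mathcal D_S)_KQu$ is contained in $Q$. If $h$ lies in this annihilator, there are $q$ and finitely many $\delta_l\in(\mathcal D_S)_K$ and $g_l\in Q$ such that
$$\epsilon_{q,\alpha}\Big(hu-\sum_l\delta_lg_lu\Big)=0.$$
For almost all $j$ the $j$-th terms satisfy the same identity, the $g_{l,j}$ lie in $Q_j$, and $\epsilon_{q,\alpha}=\epsilon_{q,\alpha_j}$. For these $j$ we have $h_ju_j\in\mathcal D_SQ_ju_j$ in $M(\alpha_j)$, whence $h_j\in Q_j$. So $h\in Q$, as claimed.

The group ${\rm Aut}(K/k)$ acts on $M_K$ and commutes with all the $D_{t,i}$ and $\epsilon_{q,\alpha}$. Hence it permutes the primes that have a witness of weight $\alpha$. By \ref{bounds}(a) the orbit of $Q$ is finite. The coefficients of the reduced Gr\"obner basis of $Q$ then have finite orbits, so they are algebraic over $k$ and lie in $k$. Thus $Q=K\otimes_kQ_0$, where $Q_0=Q\cap S$.

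The ideal $Q_0$ is finitely generated and the $Q_j$ are distinct, so $Q_0\subsetneq Q_j$ for almost all $j$. Let $c=\dim S/Q_0$ and choose $i$ with $\binom{i+c}{c}>C'(i+1)^{c-1}$. Some $c$ of the variables are algebraically independent modulo $Q_0$, so \ref{bounds}(b) gives
$$H_{Q_0}(i)\geq\binom{i+c}{c}>H_{Q_j}(i)$$
for almost all $j$. For these $j$ pick $h_j\in Q_j\setminus Q_0$ of degree at most $i$. The $h_j$ define an element of $Q$ that is not in $K\otimes_kQ_0$, a contradiction. \qed

\begin{theorem}\label{log}
For every $0\ne f\in R$ there is a finite set of primes that contains ${\rm Ass}(R_f/N)$ for all logarithmic submodules $N\subset R_f$.
\end{theorem}

\emph{Proof.} Enlarging $M=R_f$, we may assume that $x_1\cdots x_n$ divides $f$. There are finitely many subsets of the variables. So after renumbering it is enough to consider the primes $P$ that contain $x_1,\dots,x_r$ and no other variable. Such a prime is determined by $Q=P\cap S$, and by \ref{allweights} we need only find a witness for $Q$.

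By \ref{small} we may write $P=(N:u)$ with $N$ logarithmic and $u\in M_1$. Replace $N$ by its localization at $x_{r+1}\cdots x_n$, taken inside $M$. This does not change $(N:u)$. The new $N$ is logarithmic, since the projections in (\ref{dec}) commute with $q$-th powers. It is also stable under $\mathcal D_S$, since $D_{t,i}=x_i^{-t}E_{t,i}$.

Let $\bar u$ be the image of $u$ in $M/N$; its annihilator in $S$ is $Q$. Suppose that $\epsilon_{q,b}\bar u$ has annihilator $Q$. Then $Q$ is the intersection of the annihilators of the finitely many elements $\epsilon_{pq,b'}\bar u$ with $b'\equiv b\pmod q$, so it equals one of them. Starting from $q=1$, we obtain $\alpha\in\mathbb Z_p^r$ such that every $\epsilon_{q,\alpha}\bar u$ has annihilator $Q$.

If $h\in S$ kills $u$ in the quotient of $M(\alpha)$ by the image of $N$, then $h\epsilon_{q,\alpha}u\in N$ for some $q$, and so $h\in Q$. Hence $(u,\alpha)$ is a witness for $Q$. \qed

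\medskip

We now return to mixed characteristic.

\begin{proposition}\label{model}
If $0\ne(a_0,\dots,a_n)\in\mathbb N^{n+1}$, then the ring
$$\Lambda=V[x_0,\dots,x_n]/(x_0^{a_0}\cdots x_n^{a_n}-\pi)$$
has (FA).
\end{proposition}

\emph{Proof.} The ring $V$ embeds in a complete discrete valuation ring with the same uniformizer and an algebraically closed residue field. By \ref{descent}(a) we may therefore assume that the residue field $k$ is algebraically closed. The ring $\Lambda[1/\pi]$ is smooth over a field of characteristic $0$, so it has (FA) by \cite{Ly1}. A prime containing $\pi$ contains some $x_j$ with $a_j>0$. So we may assume $a_0>0$, and it is enough to show that the submodule $H\subset H^i_I(\Lambda)$ killed by $x_0$ has finitely many associated primes.

The element $x_0$ is a non-zerodivisor and $\Lambda/x_0\Lambda=R$. Let $C^\bullet$ be the \v Cech complex of $\Lambda$ on generators of $I$, and let $\bar C^\bullet=C^\bullet/x_0C^\bullet$. Let $Z\subset C^{i-1}$ be the module of cocycles and $N$ its image in $\bar C^{i-1}$. The long exact sequence gives
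$$H\cong{\rm coker}\big(H^{i-1}_I(\Lambda)\to H^{i-1}_I(R)\big)\subset\bar C^{i-1}/N.$$

We claim that $N$ is logarithmic. Fix $j\geq1$. The substitution
$$x_0\mapsto(1+s)^{-a_j}x_0,\qquad x_j\mapsto(1+s)^{a_0}x_j$$
preserves the equation of $\Lambda$ and defines a homomorphism $\sigma:\Lambda\to\Lambda[[s]]$. It is the identity modulo $s$, so it extends compatibly to all localizations. Its coefficients are therefore endomorphisms of $C^\bullet$ and preserve $Z$. On $\bar C^\bullet$ it induces $\sum_tw^tE_{t,j}$, where $w=(1+s)^{a_0}-1$ is a non-zero element of $k[[s]]$, of order $\nu\geq1$ say. The coefficient of $s^{t\nu}$ in this sum is a non-zero multiple of $E_{t,j}$ plus a $k$-linear combination of the $E_{t',j}$ with $t'<t$. The claim follows by induction on $t$.

The module $\bar C^{i-1}$ is a finite direct sum of modules $R_f$. Filtering it by partial sums gives a finite filtration of $\bar C^{i-1}/N$ whose factors are quotients of these $R_f$ by logarithmic submodules. Now apply \ref{log}. \qed

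\medskip

We can now prove Theorem \ref{main}. Polynomial rings over $\Lambda$ have the same form as $\Lambda$, so every smooth $\Lambda$-algebra has (FA) by \ref{descent}(b). By \ref{descent}(a) we may assume that $A$ is smooth over $\Lambda_0=V[\Gamma]/(x^\gamma-\pi)$.

A normal affine monoid is the intersection of some $\mathbb N^r\times\mathbb Z^c$ with a subgroup of $\mathbb Z^{r+c}$. Changing signs in $\mathbb Z^c$, we may assume that $\gamma$ has non-negative coordinates. The inclusion $V[\Gamma]\subset V[\mathbb N^r\times\mathbb Z^c]$ splits as a map of $V[\Gamma]$-modules. Reducing modulo $x^\gamma-\pi$ gives a split map $\Lambda_0\to\Lambda'$, where $\Lambda'$ is obtained from a ring $\Lambda$ as in \ref{model} by inverting some variables. Then $A\to A\otimes_{\Lambda_0}\Lambda'$ is split and its target is smooth over $\Lambda$. Theorem \ref{main} follows from \ref{descent}(a). \qed

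\medskip

In Corollary \ref{global}, the ring $A[1/\ell]$ is smooth over $\mathbb Z$ for some integer $\ell>0$, so it has (FA) by \cite{BBLSZ}. Theorem \ref{main} applies at each of the finitely many primes dividing $\ell$. \qed

\section{Proof of Theorem \ref{complete}}

In this section $S=k[[z_1,\dots,z_m]]$, $R=S[[y]]$ and $M=R_f$, where $f$ is a non-zero multiple of $y$. Let $\mathcal D_S$ and $\mathcal D$ be the rings of differential operators of $S$ and of $R_y$. Let $\mathcal E\subset\mathcal D$ be generated by $R$, $\mathcal D_S$ and the operators $y^tD_t$, where $D_t$ is the $t$-th divided derivative in $y$. Conjugation by $y$ preserves $\mathcal E$, and $\mathcal D=\bigcup_jy^{-j}\mathcal E$.

Recall that an $F$-finite module is the limit of a system $G\to F^*G\to F^{2*}G\to\cdots$, where $G$ is finitely generated and the maps are the Frobenius pullbacks of the first one. For example, $M$ is $F$-finite over $R_y$. We use two known facts.

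\smallskip

(A) \cite[3.2, 5.6, 5.7]{Ly2} Over $S$ or $R_y$, an $F$-finite module has finite length both as an $F$-module and as a module over the differential operators. If it is simple as an $F$-module, it is a direct sum of simple modules over the differential operators.

(B) \cite[2.14]{BB} Let $L$ be a finitely generated $R$-module and let $\psi:L\to L$ be additive with $\psi(g^qv)=g\psi(v)$ for $g\in R$. Then the descending chain $\psi^j(L)$ stabilizes.

\smallskip

Let $U=M''/M'$ be a composition factor of $M$ as an $F$-module over $R_y$, and let $F:U\to U$ be induced by the $p$-th power map. For $q=p^e$, every $v\in U$ is uniquely a sum
\begin{equation}\label{dec2}
v=\sum_{0\leq b,c_1,\dots,c_m<q}y^bz^cF^e(v_{b,c}).
\end{equation}
Let $\kappa(v)$ be the component for $q=p$ with all indices equal to $p-1$. Then $\kappa(g^pv)=g\kappa(v)$, and in (\ref{dec2}) we have $v_{b,c}=\kappa^e(y^{q-1-b}z^{q-1-c}v)$, with $q-1-c$ taken coordinatewise.

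The image of $M''\cap f^{-1}R$ in $U$ is a finitely generated $R$-module stable under $\kappa$. It contains all the components of any given $v$ once $q$ is large, so it is non-zero. By (\ref{dec2}), $\kappa$ kills no non-zero submodule. So (B) provides a finitely generated $R$-submodule $0\ne L\subset U$ with $\kappa(L)=L$.

For $t=a/p^e\geq0$ put $J(t)=\kappa^e(y^aL)$. This submodule of $L$ depends only on $t$, it decreases as $t$ increases, and
$$J(t+1)=yJ(t),\qquad \kappa J(t)=J(t/p).$$

\begin{proposition}\label{discrete}
(cf. \cite{BMS,KLZ}) The function $J$ takes finitely many values on $[0,1]$.
\end{proposition}

\emph{Proof.} Since $L$ is Noetherian, for every real $t\geq0$ the function $J$ is constant on some interval $(t,t+\varepsilon)$. Let $T$ be the set of real $t>0$ such that $J$ takes infinitely many values on every neighborhood of $t$. Then $T$ is closed and countable, and we must show that it is empty.

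The two identities above show that $pT\subset T$, and that for $t>0$ we have $t\in T$ if and only if $t+1\in T$. So the image of $T$ in $\mathbb R/\mathbb Z$ is compact, countable and stable under multiplication by $p$. Suppose it is non-empty. Its last non-empty Cantor--Bendixson derivative is finite. It is also stable under multiplication by $p$, because that map is a local homeomorphism. Hence it contains a periodic point, and $T$ contains a number $t=a/(q-1)$ with $a$ a positive integer and $q=p^e>1$.

Put $\psi(v)=\kappa^e(y^av)$. Then $J(t-tq^{-j})=\psi^j(L)$, which is eventually constant by (B). So $J$ is constant on an interval to the left of $t$, as well as on one to the right. This contradicts $t\in T$. \qed

\begin{proposition}\label{lattice}
Let $N_0=\mathcal EL$. Then $N_0[1/y]=U$, and $N_0/yN_0$ has finite length over $\mathcal D_S$.
\end{proposition}

\emph{Proof.} For $q=p^e$ put
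$$N^{(e)}=\bigoplus_{b,c}y^bz^cF^e\Big(J\Big(\frac{q-1-b}{q}\Big)\Big),$$
with $b$ and $c$ as in (\ref{dec2}). This is an $R$-submodule containing $L$. The operators $y^tD_t$ and the divided derivatives in the $z_j$ of order $t<q$ act in (\ref{dec2}) on the monomials $y^bz^c$ only, so they preserve $N^{(e)}$. They also generate it from $L$: project $L$ to a summand with $c=(q-1,\dots,q-1)$, and then differentiate in $z$. Hence $N_0$ is the increasing union of the $N^{(e)}$. In particular $N_0[1/y]=\bigcup_eR_yF^e(L)$. This is a non-zero $F$-submodule of $U$, so it equals $U$.

The module $yN^{(e)}$ is given by the same formula with $J(\frac{q-b}q)$ in place of $J(\frac{q-1-b}q)$. Therefore
$$N^{(e)}/yN^{(e)}\cong F^{e*}\Big(\bigoplus_{a=0}^{q-1}J\big(\tfrac aq\big)\big/J\big(\tfrac{a+1}q\big)\Big),$$
where $a=q-1-b$ and $F^{e*}$ is the Frobenius pullback over $S$. Let $G$ be the direct sum of the quotients $J'/J''$ of consecutive values of $J$ on $[0,1]$. By \ref{discrete} it is a finitely generated $S$-module, and for all large $e$ it is the module in parentheses.

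It remains to identify the transition maps. Let $v\in J'$, and let $v_{b,c}$ be its components for $q=p$. Define $\beta:G\to F^*G$ on $J'/J''$ by
$$\beta(v)=\sum_{b,c}z^c\otimes[v_{b,c}],\qquad [v_{b,c}]\in\kappa(y^{p-1-b}J')/\kappa(y^{p-1-b}J'').$$
If $J'=J(\frac aq)$ and $J''=J(\frac{a+1}q)$ with $q$ large, the last quotient is $J(\frac{a'}{pq})/J(\frac{a'+1}{pq})$ with $a'=a+(p-1-b)q$. So it is zero or one of the summands of $G$. Substituting $v=\sum y^bz^cF(v_{b,c})$ into $F^e(v)$ shows that, for large $e$, the inclusion $N^{(e)}\subset N^{(e+1)}$ induces $F^{e*}\beta$ modulo $y$. As $\beta$ does not depend on $e$, the module $N_0/yN_0$ is $F$-finite over $S$, with its standard $\mathcal D_S$-structure. Now apply (A). \qed

\begin{theorem}\label{log2}
There is a finite set of primes of $R$ that contains ${\rm Ass}(M/N)$ for all $\mathcal E$-submodules $N\subset M$.
\end{theorem}

\emph{Proof.} By (A) it is enough to prove this with $M$ replaced by a simple $\mathcal D$-module $U'$ that is a direct summand of some $U$ as above. Let $N'$ be the projection of $N_0$ to $U'$. By \ref{lattice} it is a finitely generated $\mathcal E$-module with $N'[1/y]=U'$, and $N'/yN'$ has finite length over $\mathcal D_S$.

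If $N=0$, then $U'/N$ has one associated prime. If $N\ne0$, then $N[1/y]=U'$ by simplicity. In this case every associated prime $P=(N:u)$ contains $y$, so it is determined by $P\cap S$. Choose $j$ with $y^jN'\subset N$ and $u\in y^{-j}N'$. Then $P\cap S$ is associated to a quotient of the $\mathcal D_S$-module $y^{-j}N'/y^jN'$. This module has a filtration by $2j$ copies of $N'/yN'$. So $P\cap S$ is the associated prime of a composition factor of $N'/yN'$. \qed

\medskip

Now let $A$ be as in Theorem \ref{complete}. It is a regular local ring, so by \cite{NB2} only finitely many associated primes of $H^i_I(A)$ do not contain $p$. For the others we repeat the proof of \ref{model}. We may assume that $k$ is algebraically closed, and by symmetry it is enough to treat the primes containing $x$. We have $A/xA=R$. The substitutions
$$(x,y)\mapsto\big((1+s)^{-\mu}x,\ (1+s)^\lambda y\big)\qquad\text{and}\qquad z_j\mapsto z_j+s$$
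define homomorphisms $A\to A[[s]]$. As before, they show that the image $N$ of the \v Cech cocycles of $A$ is an $\mathcal E$-submodule of $\bar C^{i-1}$. Hence $\bar C^{i-1}/N$ has a finite filtration whose factors embed in modules to which \ref{log2} applies. This proves Theorem \ref{complete}. \qed

\section{Some open problems}

1. Does $V[[x_1,\dots,x_n]]/(x_1\cdots x_r-\pi)$ have (FA) for all $r\geq3$? Neither of our arguments applies. Section 3 uses the degrees of polynomials, and Section 4 uses the fact that the modules $J(t)$ are totally ordered.

\medskip

2. Let $A$ be regular and finitely generated over $V$, with special fiber supported on a normal crossings divisor. Then locally $\pi=ux_1^{a_1}\cdots x_r^{a_r}$ with $u$ a unit. If the residue field is perfect and some $a_i$ is prime to $p$, the unit can be absorbed \'etale locally and Theorem \ref{main} applies. Does (FA) hold when $p$ divides all the $a_i$?

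\medskip

3. Are the Bass numbers of $H^i_I(A)$ finite for every semistable $A$? Proposition \ref{growth} bounds the length in each weight, but it does not bound the number of weights that occur in a socle.

\medskip

4. The proof of \ref{allweights} is not effective. Is the number of primes in Theorem \ref{log} bounded in terms of $n$ and $\deg f$ alone, independently of $p$?

\end{document}
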